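\documentclass[a4paper]{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{construction}[theorem]{Construction}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\numberwithin{equation}{section}

\renewcommand{\ge}{\geqslant}
\renewcommand{\le}{\leqslant}
\def\Z{\mathbb Z}
\def\Q{\mathbb Q}
\def\R{\mathbb R}
\def\F{\mathbb F}
\def\kk{\Bbbk}
\def\sK{\mathcal K}
\def\sL{\mathcal L}
\def\sM{\mathcal M}
\def\sN{\mathcal N}
\def\sC{\mathcal C}
\def\sP{\mathcal P}
\def\racg{\mbox{\it RC\/}}
\newcommand{\rk}{\mathcal R_{\mathcal K}}
\DeclareMathOperator{\cd}{cd}
\DeclareMathOperator{\lk}{lk}

\begin{document}

\title[Polyhedral products and cohomological dimension]{Polyhedral
products and the cohomological dimension of hyperbolic groups}
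\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
To a finite simplicial complex we assign a torsion-free hyperbolic
group whose cohomological dimension over any field is the top degree
of the homology of the real moment-angle complex. Iterated polyhedral
products then give hyperbolic groups of rational cohomological
dimension $(5^n-1)/2$ and integral cohomological dimension
$3(6^n-1)/5$. This settles the question of whether the ratio of the two
dimensions can be less than~$2/3$. In fact, every rational number in
$(0,1]$ occurs as such a ratio.
\end{abstract}

\maketitle

\section{Introduction}
The \emph{cohomological dimension} $\cd_R\Gamma$ of a group $\Gamma$
over a ring $R$ is the largest $n$ such that $H^n(\Gamma;M)\ne0$ for
some $R\Gamma$-module~$M$. One always has
$\cd_\Q\Gamma\le\cd_\Z\Gamma$, and the inequality can be strict even
when $\Gamma$ has a finite classifying space. Bestvina and
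Mess~\cite{be-me91} found a torsion-free hyperbolic group with
$\cd_\Q\Gamma=2$ and $\cd_\Z\Gamma=3$, as a subgroup of finite index in
a Coxeter group. Further examples of this kind were studied by Dicks
and Leary~\cite{di-le98} and Dranishnikov~\cite{dran97}. Taking direct
powers increases the difference of the two dimensions, but destroys
hyperbolicity and does not change their ratio. The problem
list~\cite{kapo} asks whether there is a torsion-free hyperbolic group
with
\[
  \frac{\cd_\Q\Gamma}{\cd_\Z\Gamma}<\frac23;
\]
see also~\cite{best96} and~\cite{dran07} for related questions. To our
knowledge, no group with a finite classifying space, hyperbolic or not,
was known to satisfy this inequality. We show that the ratio can be
arbitrarily small.

Our starting point is the approach of Panov and
Veryovkin~\cite{pa-ve16} to the commutator subgroup $\racg'_\sK$ of the
right-angled Coxeter group of a simplicial complex~$\sK$. This subgroup
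is the fundamental group of a polyhedral product, the \emph{real
moment-angle complex}~$\rk$, which is aspherical exactly when $\sK$ is
flag. The homology of $\rk$ is a sum over the full subcomplexes
of~$\sK$. In~\cite{pa-ve16} the full subcomplexes are used to decide
when $\racg'_\sK$ is free and to find its minimal number of generators.
We use them in the same way to compute cohomological dimension. The
relevant invariant is the top degree $\lambda_\kk(\sK)$ of the homology
of $\rk$ over a field~$\kk$.

The construction has two steps. Let $\sK$ be the six-vertex
triangulation of~$\R P^2$, and let $X$ be a contractible space with a
subspace~$A$. The mod~$2$ homology of the polyhedral product
$(X,A)^\sK$ involves all six copies of~$A$, whereas each summand of its
rational homology involves at most five. By iteration we obtain
complexes $\sK_n$ for which $\lambda_{\F_2}$ grows as~$6^n$ and
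$\lambda_\Q$ grows as~$5^n$. These complexes are not flag, so their real
moment-angle complexes are not aspherical. In the second step we modify
$\rk$ so that it becomes aspherical for \emph{every}~$\sK$. The faces of
$\rk$ correspond to certain simplices in the boundary of a
cross-polytope. We replace this boundary by one of the $7$-large
complexes of Januszkiewicz and \'Swi\c atkowski~\cite{ja-sw06}. The
components of the resulting space are classifying spaces of hyperbolic
groups (Theorem~\ref{asph}).

In Theorem~\ref{cdformula} we prove that these groups have
cohomological dimension $\lambda_\kk(\sK)$ over every field~$\kk$. In
Theorem~\ref{main} we deduce that for each $n\ge1$ there is a
torsion-free hyperbolic group $\Gamma_n$ with
\[
  \cd_\Q\Gamma_n=\frac{5^n-1}2,\qquad
  \cd_\Z\Gamma_n=\frac{3(6^n-1)}5 .
\]
Theorem~\ref{profile} shows that the dimensions at finitely many primes
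can be prescribed independently in a range which is superlinear
in~$\cd_\Q\Gamma$. It follows that all rational numbers in $(0,1]$
occur as ratios, and that the dimension of a product of two hyperbolic
groups can exceed that of each factor by an arbitrarily small
proportion (Corollary~\ref{ratios}).

Substitution of simplicial complexes and its effect on Betti numbers
were studied by Ayzenberg~\cite{ayze13}. Amplifying a small gap by
iterated substitution is a standard device in the complexity theory of
Boolean functions, see~\cite{ni-sz94}. The substantial results which we
use without proof in the construction are those of~\cite{ja-sw06}; they
are stated in Theorem~\ref{js}.

\section{Preliminaries}
All simplicial complexes are finite. A complex $\sK$ on
$[m]=\{1,\ldots,m\}$ is assumed to contain $\varnothing$ and all
singletons. For $J\subset[m]$ and $I\in\sK$, the \emph{full subcomplex}
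and the \emph{link} are
\[
  \sK_J=\{F\in\sK\colon F\subset J\},\qquad
  \lk I=\{F\in\sK\colon F\cap I=\varnothing,\ F\cup I\in\sK\}.
\]
Each is regarded as a complex on its own set of vertices. We write
$\sK\setminus v$ for $\sK_{[m]\setminus\{v\}}$. In this section
homology is taken with coefficients in a field~$\kk$, and
$\widetilde H_{-1}(\{\varnothing\})=\kk$.

\begin{construction}[polyhedral product]
For a pair of spaces $(X,A)$ and a complex $\sK$ on~$[m]$, put
\[
  (X,A)^\sK=\bigl\{(x_1,\ldots,x_m)\in X^m\colon
  \{i\colon x_i\notin A\}\in\sK\bigr\}.
\]
The \emph{real moment-angle complex} is $\rk=(D^1,S^0)^\sK$, where
$D^1=[-1,1]$ and $S^0=\{-1,1\}$.
\end{construction}

The next statement is the homological form of a decomposition due to
Bahri, Bendersky, Cohen and Gitler~\cite{b-b-c-g10}. Over a field it
has a short proof.

\begin{proposition}\label{pphom}
Let $X$ be a finite contractible cell complex and let $A$ be a nonempty
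subcomplex. There is an isomorphism of graded vector spaces
\[
  H_*\bigl((X,A)^\sK\bigr)\cong
  \bigoplus_{J\subset[m]}\,\bigoplus_{n\ge0}
  \widetilde H_{n-1}(\sK_J)\otimes\widetilde H_*(A)^{\otimes|J|},
\]
where $\widetilde H_{n-1}(\sK_J)$ is placed in degree~$n$.
\end{proposition}
\begin{proof}
Split the cellular chain complex of $A$ as $C_*(A)=\kk\oplus H\oplus E$,
where $\kk$ is spanned by a vertex, $H\oplus E$ is the kernel of the
augmentation, $H\cong\widetilde H_*(A)$ consists of cycles, and $E$ is
acyclic. As $X$ is contractible, there is a graded subspace
$H'\subset C_*(X)$ which the differential maps isomorphically onto~$H$.
No nonzero element of $H$ is a boundary in $C_*(A)$, so
$H'\cap C_*(A)=0$. An acyclic subcomplex of a complex of vector spaces
is a direct summand. Hence there is a decomposition into subcomplexes
\begin{equation}\label{four}
  C_*(X)=\kk\oplus(H\oplus H')\oplus E\oplus E'
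\end{equation}
with $E'$ acyclic.

The chain complex of $(X,A)^\sK$ is the sum of those $m$-fold tensor
products of the spaces $\kk,H,H',E,E'$ in which the positions occupied
by $H'$ or $E'$ form a face of~$\sK$. It splits into subcomplexes
according to the summand of~\eqref{four} chosen in each position. If
$E$ or $E'$ is chosen somewhere, then the subcomplex has an acyclic
tensor factor, and so is acyclic. Otherwise, let $J$ be the set of
positions where $H\oplus H'$ is chosen. The subcomplex is then the
tensor product of $H^{\otimes|J|}$ with the augmented chain complex
of~$\sK_J$, in which a face $I$ has degree~$|I|$.
\end{proof}

For $(X,A)=(D^1,S^0)$ we recover the formula
$H_n(\rk)\cong\bigoplus_J\widetilde H_{n-1}(\sK_J)$ used
in~\cite{pa-ve16}. The \emph{Leray number} of $\sK$ over $\kk$ is
\begin{equation}\label{leray}
\begin{aligned}
  \lambda_\kk(\sK)&=\max\{n\colon H_n(\rk)\ne0\}\\
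  &=\max\{n\colon\widetilde H_{n-1}(\sK_J)\ne0
  \text{ for some }J\subset[m]\}.
\end{aligned}
\end{equation}
It depends only on the characteristic of~$\kk$. It is positive unless
$\sK$ is a simplex or~$\{\varnothing\}$, because $\sK_J$ is a sphere
when $J$ is a minimal non-face. The following properties are standard,
compare~\cite{ka-me06}.

\begin{lemma}\label{links}
For each vertex $v$ of $\sK$,
\[
  \max\bigl(\lambda_\kk(\sK\setminus v),\lambda_\kk(\lk v)\bigr)
  \le\lambda_\kk(\sK)\le
  \max\bigl(\lambda_\kk(\sK\setminus v),\lambda_\kk(\lk v)+1\bigr).
\]
In particular, $\widetilde H_{n-1}(\lk I)=0$ for all $I\in\sK$ and
$n>\lambda_\kk(\sK)$.
\end{lemma}
\begin{proof}
Clearly $\lambda_\kk(\sK\setminus v)\le\lambda_\kk(\sK)$. For
$J\subset[m]\setminus\{v\}$, the complex $\sK_{J\cup\{v\}}$ is the
union of $\sK_J$ and a cone over $(\lk v)_J$. This gives an exact
sequence
\begin{multline*}
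  \widetilde H_n(\sK_{J\cup\{v\}})\to\widetilde H_{n-1}((\lk v)_J)\to
  \widetilde H_{n-1}(\sK_J)\\
  \to\widetilde H_{n-1}(\sK_{J\cup\{v\}})\to
  \widetilde H_{n-2}((\lk v)_J).
\end{multline*}
If $n>\lambda_\kk(\sK)$, then the first and third terms vanish, and so
does the second. If $n$ exceeds both $\lambda_\kk(\sK\setminus v)$ and
$\lambda_\kk(\lk v)+1$, then the third and fifth terms vanish, and so
does the fourth. This proves the inequalities. The last assertion
follows by taking the links of the vertices of $I$ in turn.
\end{proof}

\begin{construction}[substitution, see~\cite{ayze13}]
Let $\sK$ and $\sL$ be complexes on $[m]$ and~$[l]$. For
$F\subset[m]\times[l]$ put $F_i=\{j\colon(i,j)\in F\}$. Define a
complex on $[m]\times[l]$ by
\[
  \sK\circ\sL=\bigl\{F\colon\{i\colon F_i\notin\sL\}\in\sK\bigr\}.
\]
A point of a cube lies in a real moment-angle complex exactly when the
positions of its coordinates different from $\pm1$ form a face.
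Therefore,
\begin{equation}\label{iterate}
  \mathcal R_{\sK\circ\sL}=\bigl((D^1)^l,\mathcal R_\sL\bigr)^\sK .
\end{equation}
\end{construction}

\begin{proposition}\label{subst}
If $\lambda_\kk(\sL)>0$, then
\[
  \lambda_\kk(\sK\circ\sL)=\max\bigl\{n+|J|\,\lambda_\kk(\sL)\colon
  J\subset[m],\ \widetilde H_{n-1}(\sK_J)\ne0\bigr\}.
\]
\end{proposition}
\begin{proof}
The top degree of $\widetilde H_*(\mathcal R_\sL)$ is
$\lambda_\kk(\sL)$. Apply Proposition~\ref{pphom} to~\eqref{iterate}.
\end{proof}

\begin{example}\label{lerexa}\

\textbf{1.} The boundary of an $a$-dimensional simplex has
$\lambda_\kk(\partial\varDelta^a)=a$ for all~$\kk$.

\smallskip

\textbf{2.} Let $p$ be a prime, and let $\sM$ be a triangulation with
$q$ vertices of the Moore space $S^1\cup_p D^2$. Let $\sL$ be a complex
with positive Leray numbers. If $\kk$ has characteristic~$p$, then
$H_2(\sM)\ne0$, and hence
\begin{equation}\label{charp}
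  \lambda_\kk(\sM)=3,\qquad
  \lambda_\kk(\sM\circ\sL)=3+q\,\lambda_\kk(\sL).
\end{equation}
Over a field of any other characteristic $\sM$ is an acyclic
$2$-dimensional complex, so its subcomplexes have $H_2=0$. Thus
$\widetilde H_{n-1}(\sM_J)\ne0$ implies $n\le2$ and $|J|\le q-1$, which
gives
\begin{equation}\label{charother}
  \lambda_\kk(\sM)\le2,\qquad
  \lambda_\kk(\sM\circ\sL)\le2+(q-1)\,\lambda_\kk(\sL).
\end{equation}

\smallskip

\textbf{3.} For $p=2$ we may take $q=6$ and the triangulation of
$\R P^2$ with triangles
\[
  123,\ 134,\ 145,\ 156,\ 126,\ 235,\ 346,\ 245,\ 356,\ 246.
\]
Its full subcomplex on $\{2,\ldots,6\}$ is a M\"obius band, which has
$H_1\ne0$ over every field. So both inequalities
in~\eqref{charother} are equalities in this case.
\end{example}

\section{Classifying spaces}
A simplicial complex is \emph{flag} if every set of pairwise adjacent
vertices is a simplex. It is \emph{$7$-large} if it is flag and its
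$1$-skeleton has no chordless cycles of length $4$, $5$ or~$6$.

An \emph{$m$-coloured complex} is a nonempty simplicial complex $\sC$
whose vertices are coloured by elements of~$[m]$ so that every maximal
simplex has exactly one vertex of each colour. The maximal simplices
are called \emph{chambers}, and the simplices with $m-1$ vertices are
called \emph{panels}. The \emph{cotype} $I(\sigma)\subset[m]$ of a
simplex $\sigma$ is the set of colours which do not occur in~$\sigma$.

\begin{theorem}[Januszkiewicz--\'Swi\c atkowski~\cite{ja-sw06}]\label{js}\
\begin{itemize}
\item[(a)] A finite connected $7$-large complex is aspherical, and its
fundamental group is hyperbolic.
\item[(b)] For all $m\ge2$ and $r\ge2$ there is a finite $7$-large
$m$-coloured complex in which every panel lies in exactly $r$ chambers.
\end{itemize}
\end{theorem}

Statement (a) is \cite[Theorems~4.1 and~2.1]{ja-sw06}. Statement (b)
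appears in~\cite[Proposition~19.1]{ja-sw06} in the following form. For
any simplex $\varDelta$ and any finite groups assigned to its faces of
codimension one, there is a simplex of finite groups over $\varDelta$,
with these groups in codimension one and the trivial group
at~$\varDelta$, whose universal development is $7$-systolic (simply
connected, with $7$-large links). Take $\dim\varDelta=m$ and groups of
order~$r$. The link of a vertex in the development, coloured by the
projection to~$\varDelta$, is then a complex as in~(b).

\begin{construction}[the space $\rk(\sC)$]\label{rkc}
Let $\sC$ be an $m$-coloured complex, and let $\sK$ be a complex on
$[m]$ with $[m]\notin\sK$. Consider the set
\[
  \sP=\{\sigma\in\sC\colon I(\sigma)\in\sK\},
\]
ordered by inclusion. It contains all chambers and panels, and does not
contain~$\varnothing$. If $\sigma\in\sP$, then every simplex of $\sC$
containing $\sigma$ also belongs to~$\sP$. We define $\rk(\sC)$ to be
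the order complex of~$\sP$. Its simplices are the chains
$\sigma_0\supsetneq\cdots\supsetneq\sigma_n$ in~$\sP$.
\end{construction}

\begin{example}
Let $\sC=G*\cdots*G$ be the join of $m$ copies of a finite set~$G$.
Its face poset, with $\varnothing$ included, is the $m$th power of the poset $\{\varnothing\}\cup G$,
whose order complex is the cone~$CG$. It follows that $\rk(\sC)$ is a
triangulation of the polyhedral product $(CG,G)^\sK$. For $|G|=2$ the
complex $\sC$ is the boundary of a cross-polytope, and $\rk(\sC)$ is
the barycentric subdivision of~$\rk$. By~\cite[\S3]{pa-ve16}, for
$|G|\ge2$ these spaces are aspherical only when $\sK$ is flag.
\end{example}

The joins in this example contain many chordless $4$-cycles. For
$7$-large $\sC$ no flag condition on $\sK$ is needed.

\begin{theorem}\label{asph}
In Construction~\ref{rkc}, assume that $\sC$ is $7$-large. Then every
connected component of $\rk(\sC)$ is aspherical, and its fundamental
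group is torsion-free and hyperbolic.
\end{theorem}

The proof uses the \emph{face complex} $\sC^f$. Its vertices are the
nonempty simplices of~$\sC$, and a set of them spans a simplex when
their union belongs to~$\sC$. The following lemma is due to Haglund,
see~\cite{ja-sw10}.

\begin{lemma}\label{face}
If $\sC$ is $7$-large, then so is $\sC^f$.
\end{lemma}
\begin{proof}
The union of pairwise adjacent vertices of $\sC^f$ is a set of pairwise
adjacent vertices of~$\sC$. Hence $\sC^f$ is flag.

Suppose that $\sC^f$ has a chordless cycle $\sigma_1,\ldots,\sigma_l$
with $4\le l\le6$. Among all such cycles, choose one with the fewest
terms that are not singletons. There is at least one such term, since
$\sC$ is $7$-large, and we may assume that it is~$\sigma_l$. As
$\sigma_2\cup\sigma_l\notin\sC$ and $\sC$ is flag, there is a vertex
$v\in\sigma_l$ with $\sigma_2\cup\{v\}\notin\sC$. Both
$\sigma_1\cup\{v\}$ and $\sigma_{l-1}\cup\{v\}$ belong to~$\sC$. Let
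$j\ge3$ be the least index with $\sigma_j\cup\{v\}\in\sC$; then
$j\le l-1$.

We have $\sigma_i\cup\{v\}\notin\sC$ for $2\le i\le j-1$. In particular
$\{v\}$ differs from these~$\sigma_i$. It also differs from $\sigma_1$
and $\sigma_j$, which are adjacent to $\sigma_2$ and $\sigma_{j-1}$
respectively. Thus $\{v\},\sigma_1,\ldots,\sigma_j$ is a chordless
cycle of length between $4$ and~$l$ with fewer terms that are not
singletons. This contradicts our choice.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{asph}]
Let $\sN$ be the full subcomplex of $\sC^f$ on the vertex set~$\sP$. It
is $7$-large by Lemma~\ref{face}. Assigning to a nonempty simplex of
$\sN$ the union of its elements defines an order-preserving map from
the face poset of $\sN$ to~$\sP$. For $\sigma\in\sP$, the preimage of
$\sP_{\le\sigma}=\{\tau\in\sP\colon\tau\subset\sigma\}$ consists of all
nonempty subsets of~$\sP_{\le\sigma}$. This is the face poset of a
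simplex, so it is contractible. By Quillen's fibre
lemma~\cite[Proposition~1.6]{quil78}, an order-preserving map with this
property is a homotopy equivalence. Hence $\rk(\sC)\simeq\sN$, and
Theorem~\ref{js}~(a) applies to each component. Finally, the
fundamental group of a finite aspherical complex is torsion-free.
\end{proof}

\section{The cohomological dimension}
We now compute the dimensions of the groups provided by
Theorem~\ref{asph}. The upper bound comes from the links of~$\sK$, and
the lower bound from its full subcomplexes.

\begin{theorem}\label{cdformula}
Let $\sK$ be a complex on $[m]$ with $[m]\notin\sK$. Let $\sC$ be a
$7$-large $m$-coloured complex in which every panel lies in exactly
$m+1$ chambers, and let $\Gamma_\sK$ be the fundamental group of a
connected component $X$ of~$\rk(\sC)$. Then
\begin{itemize}
\item[(a)] $\Gamma_\sK$ is a torsion-free hyperbolic group;
\item[(b)] $\cd_\kk\Gamma_\sK=\lambda_\kk(\sK)$ for every field~$\kk$;
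\item[(c)] $\cd_\Z\Gamma_\sK=\max_\kk\lambda_\kk(\sK)$.
\end{itemize}
\end{theorem}

Such a complex $\sC$ exists by Theorem~\ref{js}~(b). The group
$\Gamma_\sK$ depends on $\sC$ and~$X$, but any choice will do for our
purposes.

\begin{proof}
By Theorem~\ref{asph}, statement (a) holds and $X$ is a classifying
space for~$\Gamma_\sK$.

\smallskip

\emph{Upper bounds.} Let $M$ be a $\Gamma_\sK$-module, viewed as a
local system on~$X$. Let $X_s$ be the full subcomplex of $X$ on the
vertices $\sigma$ with $|\sigma|\le s$. Then $X_0$ is empty and
$X_m=X$. Distinct simplices of the same size are incomparable. So $X_s$
is obtained from $X_{s-1}$ by attaching, for each vertex $\sigma$ of
$X$ with $|\sigma|=s$, a cone over the order complex of
$\{\tau\in\sP\colon\tau\subsetneq\sigma\}$. The cotype identifies this
poset, reversing the order, with
$\{F\in\sK\colon F\supsetneq I(\sigma)\}$. The base of the cone is
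therefore the barycentric subdivision of the link $\lk I(\sigma)$
in~$\sK$. A local system on a cone is constant, and excision gives
\begin{equation}\label{filtr}
  H^n(X_s,X_{s-1};M)\cong\bigoplus_{|\sigma|=s}
  \widetilde H^{n-1}\bigl(\lk I(\sigma);M\bigr),
\end{equation}
with constant coefficients on the right.

If $M$ is a $\kk\Gamma_\sK$-module and $n>\lambda_\kk(\sK)$, then
\eqref{filtr} vanishes for all $s$ by Lemma~\ref{links}. Hence
$H^n(X;M)=0$, and $\cd_\kk\Gamma_\sK\le\lambda_\kk(\sK)$.

If $n>\max_\kk\lambda_\kk(\sK)$, then
$\widetilde H_{n-1}(\lk I;\F_p)=0$ for all $I\in\sK$ and all
primes~$p$. This means that $\widetilde H_{n-1}(\lk I;\Z)=0$ and that
$\widetilde H_{n-2}(\lk I;\Z)$ is free. By the universal coefficient
theorem, \eqref{filtr} then vanishes for every~$M$. Hence
$\cd_\Z\Gamma_\sK\le\max_\kk\lambda_\kk(\sK)$.

\smallskip

\emph{Lower bounds.} Fix a field $\kk$, which will be the coefficient
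ring of all chains, and a subset $J\subset[m]$. We show that
$\widetilde H_{n-1}(\sK_J)$ is a direct summand of $H_n(X)$.
By~\eqref{leray}, this implies
$\cd_\kk\Gamma_\sK\ge\lambda_\kk(\sK)$. Since $\cd_\Z\ge\cd_\kk$, it
will complete the proof of both (b) and~(c).

Let $\varOmega$ be the set of chambers of $\sC$ which are vertices
of~$X$. It is nonempty, because every simplex lies in a chamber. Two
chambers with a common panel belong to the same component
of~$\rk(\sC)$. So each panel of a chamber from $\varOmega$ lies in
exactly $m+1$ chambers from~$\varOmega$, and the number of these panels
is $m|\varOmega|/(m+1)<|\varOmega|$. It follows that the linear system
\begin{equation}\label{weights}
  \sum_{c\in\varOmega,\;c\supset\pi}\varepsilon(c)=0
  \qquad\text{for every panel }\pi
\end{equation}
has a nonzero solution $\varepsilon\colon\varOmega\to\kk$. After
rescaling, we have $\varepsilon(c_0)=1$ for some $c_0\in\varOmega$.
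Write $c_0=\tau\sqcup\tau'$, where $\tau$ consists of the vertices with
colours in~$J$.

Let $Q$ be the order complex of the poset $\sK$, with $\varnothing$
included, and let $Q^J$ be its full subcomplex on
$\{I\in\sK\colon I\cap J\ne\varnothing\}$. The complex $Q$ is a cone.
The order-preserving map $I\mapsto I\cap J$ satisfies
$I\cap J\subset I$, so it gives a deformation retraction of $Q^J$ onto
the barycentric subdivision of~$\sK_J$. Therefore,
\[
  H_n(Q,Q^J)\cong\widetilde H_{n-1}(\sK_J).
\]
It remains to construct chain maps
\[
  C_*(Q,Q^J)\stackrel\alpha\longrightarrow C_*(X)
  \stackrel\beta\longrightarrow C_*(Q,Q^J)
\]
whose composite is the identity. We write the simplices of $Q$ as
$I_0\subsetneq\cdots\subsetneq I_n$ and those of $X$ as
$\sigma_0\supsetneq\cdots\supsetneq\sigma_n$, and orient them
accordingly. A simplex of $Q$ lies in $Q^J$ exactly when
$I_0\cap J\ne\varnothing$.

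For $c\in\varOmega$, let $\iota_c\colon Q\to X$ be the simplicial
embedding which sends $I$ to the face of $c$ of cotype~$I$. Put
\[
  \alpha=\sum_{c\in\varOmega,\;c\supset\tau'}\varepsilon(c)\,
  (\iota_c)_*\colon\; C_*(Q)\to C_*(X).
\]
We check that $\alpha$ vanishes on every simplex
$z=(I_0\subsetneq\cdots\subsetneq I_n)$ of~$Q^J$. Choose
$j\in I_0\cap J$, and group the chambers $c\supset\tau'$ according to
their panels of cotype~$\{j\}$. Such a panel contains~$\tau'$, so each
group consists of \emph{all} chambers containing the panel. The simplex
$\iota_c(z)$ consists of faces of the panel, so it is the same for all
$c$ in the group. Now $\alpha(z)=0$ by~\eqref{weights}. Thus $\alpha$
is defined on $C_*(Q,Q^J)$.

Next, put
\[
  \beta(\sigma_0\supsetneq\cdots\supsetneq\sigma_n)=
  \begin{cases}
  \bigl(I(\sigma_0)\subsetneq\cdots\subsetneq I(\sigma_n)\bigr)
  &\text{if }\sigma_0\supset\tau,\\
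  0&\text{otherwise.}
  \end{cases}
\]
We check that $\beta$ commutes with the differential. If
$\sigma_0\not\supset\tau$, then $\beta$ vanishes on the simplex and on
all its faces. If $\sigma_0\supset\tau$, then the only term of the
boundary which needs attention is the one omitting~$\sigma_0$, in the
case when $\sigma_1\not\supset\tau$. The vertices of $\sigma_0$ have
distinct colours, so in this case $\sigma_1$ misses a colour from~$J$.
Hence $I(\sigma_1)\subsetneq\cdots\subsetneq I(\sigma_n)$ lies in $Q^J$
and is zero in $C_*(Q,Q^J)$, as required.

Finally, let $z$ be a simplex of $Q$ with $I_0\cap J=\varnothing$. The
face of cotype $I_0$ of a chamber $c$ contains $\tau$ exactly when $c$
does. So $\beta(\iota_c(z))$ equals $z$ if $c\supset\tau$, and is zero
otherwise. The only chamber containing both $\tau$ and $\tau'$
is~$c_0$. Hence $\beta\alpha(z)=\varepsilon(c_0)z=z$.
\end{proof}

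\begin{remark}
Both halves of this proof have antecedents in the theory of Coxeter
groups. The upper bound follows the principle behind Bestvina's
computation of their virtual cohomological dimension~\cite{best93},
which was extended to actions with a strict fundamental domain
in~\cite{pe-pr20}. The maps $\alpha$ and $\beta$ are modelled on
Davis's decomposition of the homology of a space with a reflection
group action~\cite{davi87}.
\end{remark}

\begin{theorem}\label{main}
For each $n\ge1$ there is a torsion-free hyperbolic group $\Gamma_n$
such that
\[
  \cd_\Z\Gamma_n=\cd_{\F_2}\Gamma_n=\frac{3(6^n-1)}5
  \qquad\text{and}\qquad
  \cd_\kk\Gamma_n=\frac{5^n-1}2
\]
for every field $\kk$ of characteristic different from~$2$. In
particular, $\cd_\Q\Gamma_n/\cd_\Z\Gamma_n\to0$ as $n\to\infty$.
\end{theorem}
\begin{proof}
Let $\sK_1$ be the six-vertex triangulation of $\R P^2$, and put
$\sK_{n+1}=\sK_1\circ\sK_n$. By Example~\ref{lerexa},
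\[
\begin{aligned}
  \lambda_{\F_2}(\sK_1)&=3,\qquad&
  \lambda_{\F_2}(\sK_{n+1})&=3+6\lambda_{\F_2}(\sK_n),\\
  \lambda_\kk(\sK_1)&=2,&
  \lambda_\kk(\sK_{n+1})&=2+5\lambda_\kk(\sK_n),
\end{aligned}
\]
where $\kk$ has characteristic different from~$2$. These recursions
give $\lambda_{\F_2}(\sK_n)=3(6^n-1)/5$ and
$\lambda_\kk(\sK_n)=(5^n-1)/2$. By Theorem~\ref{cdformula}, we can take
$\Gamma_n=\Gamma_{\sK_n}$.
\end{proof}

Thus $\cd_\Z\Gamma_n$ grows as $(\cd_\Q\Gamma_n)^{\log6/\log5}$. A gap
of the same kind can be produced at several primes at once, with
prescribed values of the dimensions.

\begin{theorem}\label{profile}
For every finite set $S$ of primes there are $\delta>0$ and $a_0$ with
the following property. Given integers $a\ge a_0$ and $b_p$, $p\in S$,
with $a\le b_p\le a^{1+\delta}$, there is a torsion-free hyperbolic
group $\Gamma$ such that
\begin{itemize}
\item[(a)] $\cd_{\F_p}\Gamma=b_p$ for $p\in S$;
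\item[(b)] $\cd_\kk\Gamma=a$ for every field $\kk$ whose characteristic
is not in~$S$;
\item[(c)] $\cd_\Z\Gamma$ is the largest of the numbers $a$ and $b_p$,
$p\in S$.
\end{itemize}
\end{theorem}

We first treat a single prime at the level of simplicial complexes.

\begin{lemma}\label{oneprime}
For every prime $p$ there are $C_p>0$ and $0<\theta_p<1$ such that for
each $b\ge1$ there is a complex $\sL$ with $\lambda_{\F_p}(\sL)=b$ and
$\lambda_\kk(\sL)\le C_p\,b^{\theta_p}$ for all fields $\kk$ of
characteristic different from~$p$.
\end{lemma}
\begin{proof}
Take $\sM$ and $q$ as in Example~\ref{lerexa}.2; note that $q\ge4$. Put
$C_p=q^2$ and $\theta_p=\log(q-1)/\log q$. Define $\sM_1=\sM$ and
$\sM_{n+1}=\sM\circ\sM_n$. These complexes are not simplices, so their
Leray numbers are positive. By~\eqref{charp} and~\eqref{charother},
\[
  \lambda_{\F_p}(\sM_n)\ge q^{n-1},\qquad
  \lambda_\kk(\sM_n)\le2\,\frac{(q-1)^n-1}{q-2}\le q^{n\theta_p}.
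\]
Choose the least $n\ge1$ with $q^{n-1}\ge b$. Then $q^n\le q^2b$, so
$\lambda_{\F_p}(\sM_n)\ge b$ and
$\lambda_\kk(\sM_n)\le C_p\,b^{\theta_p}$.

By Lemma~\ref{links}, neither deleting a vertex nor passing to its link
increases any Leray number, and at least one of these two operations
decreases $\lambda_{\F_p}$ by no more than~$1$. Repeating such
operations, we pass from $\sM_n$ to $\{\varnothing\}$, whose Leray
numbers are zero. One of the complexes along the way has
$\lambda_{\F_p}=b$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{profile}]
Choose $\delta>0$ with $(1+\delta)\theta_p<1$ for all $p\in S$. Then
choose $a_0\ge1$ so that $C_p\,a^{(1+\delta)\theta_p}\le a$ for all
$a\ge a_0$ and $p\in S$. Lemma~\ref{oneprime} provides complexes
$\sL_p$ with $\lambda_{\F_p}(\sL_p)=b_p$ and $\lambda_\kk(\sL_p)\le a$
in all other characteristics. Let $\sK$ be the disjoint union of
$\partial\varDelta^a$ and all the~$\sL_p$. By~\eqref{leray}, the Leray
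number of a disjoint union of complexes with positive Leray numbers is
the largest of these numbers. Now apply Theorem~\ref{cdformula}
to~$\sK$.
\end{proof}

\begin{corollary}\label{ratios}\
\begin{itemize}
\item[(a)] Every rational number in $(0,1]$ equals
$\cd_\Q\Gamma/\cd_\Z\Gamma$ for some torsion-free hyperbolic
group~$\Gamma$.
\item[(b)] For each $\eta>0$ there are torsion-free hyperbolic groups
$\Gamma$ and $\Lambda$ with $\cd_\Z\Gamma=\cd_\Z\Lambda=b>0$ and
$\cd_\Z(\Gamma\times\Lambda)\le(1+\eta)b$.
\end{itemize}
\end{corollary}
\begin{proof}
To obtain the ratio $u/v$ in (a), apply Theorem~\ref{profile} with
$S=\{2\}$, $a=Nu$ and $b_2=Nv$ for a large integer~$N$.

For (b), fix an integer $v\ge1/\eta$, take $a$ large, and put $b=va$.
Let $\Gamma$ and $\Lambda$ be given by Theorem~\ref{profile} for
$S=\{2\}$, $b_2=b$, and for $S=\{3\}$, $b_3=b$, respectively. Then
$G=\Gamma\times\Lambda$ satisfies
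\[
  \cd_\kk G\le\cd_\kk\Gamma+\cd_\kk\Lambda\le a+b\le(1+\eta)b
\]
for every prime field~$\kk$. Let $d=\cd_\Z G$. Since $G$ has a finite
classifying space, the $\Z G$-module $D=H^d(G;\Z G)$ is nonzero and
finitely generated, and $H^d(G;\kk G)\cong D\otimes\kk$;
see~\cite[\S VIII.6]{brow82}. The module $D$ has a simple quotient, and
a simple module is a vector space over some prime field~$\kk$. For this
field $D\otimes\kk\ne0$, so $d\le\cd_\kk G$.
\end{proof}

For comparison, the examples of Dranishnikov~\cite{dran97} give two
groups of dimension~$3$ whose product has dimension~$5$.

\begin{example}\

\textbf{1.} The complex $\sK_2$ has $36$ vertices, and the group
$\Gamma_2$ has $\cd_\Q\Gamma_2=12$ and $\cd_\Z\Gamma_2=21$. The ratio
$4/7$ is already less than~$2/3$. For $\Gamma_3$ the two dimensions are
$62$ and~$129$, and the ratio is less than~$1/2$.

\smallskip

\textbf{2.} By~\cite{be-me91}, the boundary of a nontrivial
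torsion-free hyperbolic group $\Gamma$ has covering dimension
$\cd_\Z\Gamma-1$ and rational cohomological dimension
$\cd_\Q\Gamma-1$. For $\partial\Gamma_2$ these are $20$ and~$11$. The
sequence $\partial\Gamma_n$ shows that the covering dimension of the
boundary of a hyperbolic group admits no linear bound in terms of its
rational dimension.
\end{example}

\begin{remark}
Two related questions are not settled here. All minimal non-faces of
$\sK_n$ have $3^n$ vertices, and we do not know whether
$\lambda_\Q(\sK)/\lambda_{\F_2}(\sK)$ can be arbitrarily small for
\emph{flag}~$\sK$, which is the case corresponding to the
groups~$\racg'_\sK$. We also do not know whether $\cd_\Z$ can be
unbounded on torsion-free hyperbolic groups with a fixed value
of~$\cd_\Q$.
\end{remark}

\end{document}
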